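\documentclass[a4paper,10pt]{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\swapnumbers
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
\newtheorem{rem}[subsection]{Remark}
\newtheorem{setup}[subsection]{}
\theoremstyle{plain}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}

\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\toto}{\rightrightarrows}
\newcommand{\dd}{\mathop{}\!\mathrm{d}}
\DeclareMathOperator{\Bis}{Bis}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\SL}{SL}
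\DeclareMathOperator{\supp}{supp}

\begin{document}
\title{Kazhdan's property (T) for diffeomorphism groups and bisection groups of Lie groupoids}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the identity component of the diffeomorphism group of a closed manifold of dimension at least two has Kazhdan's property (T). It has a Kazhdan set of at most $36$ elements, with a Kazhdan constant which does not depend on the manifold. More generally, consider a Lie groupoid over a compact base whose orbits have positive dimension. Then the identity component of its bisection group has property (T) if and only if no orbit is one-dimensional. The main tool is a Mautner phenomenon: in every unitary representation, a vector fixed by one suitable flow is fixed by the flows of all sections supported in an open set.
\end{abstract}

\tableofcontents

\section*{Introduction and statement of results}
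\addcontentsline{toc}{section}{Introduction and statement of results}

The bisections of a Lie groupoid $\cG=(G\toto M)$ form an infinite-dimensional Lie group $\Bis(\cG)$, see \cite{SW15}. Diffeomorphism groups, automorphism groups of principal bundles and gauge groups are of this form, and one would like to read off their representation theory from the finite-dimensional groupoid. Building on \cite{KSM02,Bos11}, Amiri and Schmeding \cite{AS19} achieved this for the joint smooth, semi-linear and local representations on spaces of bundle sections. If $\cG$ has enough bisections, these are exactly the representations induced by $\cG$.

Many unitary representations are not of this kind. Examples are those on spaces of configurations \cite{VGG75} and the energy representations \cite{GGV77}; see also \cite{Ism96,Ner96}. We show that the groupoid nevertheless decides a basic question about all unitary representations at once, namely whether the trivial representation is isolated among them.
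\medskip

Let us recall the relevant notions from \cite{Kaz67,BHV08}. A subset $Q$ of a topological group is a \emph{Kazhdan set} with \emph{Kazhdan constant} $\varepsilon>0$ if every strongly continuous unitary representation $\pi$ with a unit vector $v$ such that
$$\sup_{q\in Q}\|\pi(q)v-v\|<\varepsilon$$
has a non-zero invariant vector. The group has \emph{property (T)} if it has a compact Kazhdan set. It has \emph{property (FH)} if all its continuous affine isometric actions on real Hilbert spaces have fixed points. We write $\Bis(\cG)_0$ for the identity component of $\Bis(\cG)$.\medskip

\textbf{Theorem A} \emph{Let $\cG$ be a Lie groupoid over a compact manifold, all of whose orbits have positive dimension. The following are equivalent.}
\begin{enumerate}[(a)]
\item \emph{Every orbit has dimension at least two.}
\item \emph{$\Bis(\cG)_0$ has a finite Kazhdan set.}
\item \emph{$\Bis(\cG)_0$ has property (T).}
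\item \emph{$\Bis(\cG)_0$ has property (FH).}
\end{enumerate}

The dimension of the orbits may vary, and nothing is assumed about the isotropy groups. For instance, the identity component of the automorphism group of a principal bundle over a closed manifold of dimension at least two has property (T), whatever the structure group. For pair groupoids we obtain a statement which is uniform in the manifold, and even in its dimension.\medskip

\textbf{Theorem B} \emph{There is an absolute constant $\varepsilon_0>0$ such that for every closed manifold $M$ with $\dim M\geq2$ the group $\Diff(M)_0$ has a Kazhdan set of at most $36$ elements with Kazhdan constant $\varepsilon_0$.}\medskip

It is known that $\Diff(\mathbb S^1)_0$ does not have property (T). It has an unbounded cocycle, which is related to \cite[Section 6.8]{PS86} and underlies Navas' theorem on Kazhdan groups acting on the circle \cite{Nav02}. Our proof of (d)$\Rightarrow$(a) is a leafwise version of that construction. The main point is the implication (a)$\Rightarrow$(b). We are not aware of an earlier proof of property (T) for $\Diff(M)_0$ for any closed manifold of positive dimension.

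Property (T) is known for several other groups which are not locally compact. Shalom \cite{Sha99} proved it for the loop groups of $\SL_n(\mathbb C)$, $n\geq3$, and Cornulier \cite{Cor06} for more general groups of maps. There the target is already a Kazhdan group. A second family consists of the unitary group \cite{Bek03}, many oligomorphic groups \cite{Tsa12} and finally all Roelcke precompact Polish groups \cite{Iba21}. On these groups every continuous length function is bounded. This fails for $\Diff(M)_0$, as the growth of derivatives shows.

On the way to Theorem A we find that a form of the semi-linearity assumed in \cite{AS19} holds for every unitary representation. One only has to replace $M$ by the space $\cF(M)$ of its closed subsets.\medskip

\textbf{Theorem C} \emph{Let $\cG$ be a Lie groupoid over a compact manifold $M$ whose orbits have dimension at least two, and let $\pi$ be a unitary representation of $\Bis(\cG)_0$. For $U\subseteq M$ open, let $P_U$ be the projection onto the vectors fixed by the flows of all Lie algebroid sections supported in $U$. Then $P_UP_V=P_{U\cup V}$ for all open $U,V$. There is a unique spectral measure $E$ on $\cF(M)$ with}
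$$E(\{F\mid F\cap U=\emptyset\})=P_U\quad\text{\emph{for all open }}U,$$
\emph{and it is equivariant under $\Bis(\cG)_0$.}\medskip

For diffeomorphism groups, the study of the projections $P_U$ and of spectral measures built from them goes back to Ismagilov, see \cite{Ism96}. Here Theorem C serves to glue local estimates.

Theorem A also limits the ways in which representations can be constructed. Two standard methods use Fock spaces. The bosonic one starts from a non-trivial cocycle \cite{Ara70,GGV77}. The fermionic one starts from a polarisation which is invariant only up to Hilbert--Schmidt operators, and it produces positive energy representations of loop groups and of $\Diff(\mathbb S^1)_0$ \cite{PS86}. Neither kind of input exists in higher dimensions.\medskip

\textbf{Corollary D} \emph{Let $\cG$ and $\pi$ be as in Theorem C.}
\begin{enumerate}[(a)]
\item \emph{Every continuous $1$-cocycle with coefficients in $\pi$ is a coboundary.}
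\item \emph{Let $p$ be an orthogonal projection such that $\sigma\mapsto\pi(\sigma)p\pi(\sigma)^{-1}-p$ is a continuous map into the Hilbert--Schmidt operators. Then $p$ differs by a Hilbert--Schmidt operator from an orthogonal projection commuting with $\pi$.}
\item \emph{The full group $\Bis(\cG)$ has property (T) if and only if the discrete group $\pi_0(\Bis(\cG))$ has property (T).}
\end{enumerate}

The proof of (a)$\Rightarrow$(b) in Theorem A starts from the action of $\SL_2(\R)\ltimes\R^2$ on the cylinder of oriented lines in the plane. A part of this action can be placed inside any orbit of dimension at least two. By the classical relative property (T), an almost invariant vector is then close to a vector fixed by one flow $\tau$, which moves the points of a box from one face to the opposite face. The difficulty is to pass from this single flow to an infinite-dimensional group. We use that a symmetry of $\tau$ can be switched on near one face and off near the other. Comparing the two ends shows that the matrix coefficients of $\tau$-fixed vectors, restricted to bisections supported in the box, are invariant under such symmetries. Some of these symmetries contract other flows to the identity, and this yields enough further invariance.

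Section \ref{sect:prelim} collects the facts on bisections which we need. Section \ref{sect:mautner} contains the argument just described, and Section \ref{sect:support} derives Theorem C from it. Theorems A and B and Corollary D are proved in Section \ref{sect:T}.

\section{Bisections, flows and fixed vectors}\label{sect:prelim}

This section fixes the notation and prepares the local models. Its contents are standard.

\begin{setup}[Conventions]
Manifolds are Hausdorff and have no boundary. Throughout, $\cG=(G\toto M)$ is a finite-dimensional Lie groupoid over a compact manifold, with source $\alpha$, target $\beta$, Lie algebroid $A$ and anchor $\varrho\colon A\to TM$. The orbit through $x$ has dimension $\operatorname{rank}\varrho_x$. For $U\subseteq M$ open we regard $\Gamma_c(A|_U)$ as a subspace of $\Gamma(A)$, which carries the $C^\infty$-topology.

A \emph{bisection} is a smooth section $\sigma$ of $\alpha$ such that $\beta\circ\sigma\in\Diff(M)$. The product is $(\sigma\sigma')(x)=\sigma(\beta(\sigma'(x)))\sigma'(x)$, and $\sigma.x:=\beta(\sigma(x))$ is a left action on $M$.\footnote{This is the convention of \cite{SW15}. In \cite{AS19} source and target are exchanged, which gives an isomorphic group.} With the $C^\infty$-topology, $\Bis(\cG)$ is a regular Fr\'echet Lie group \cite{SW15}. Unitary representations are always strongly continuous.
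\end{setup}

\begin{setup}[Flows]\label{setup:flows}
A section $\xi\in\Gamma(A)$ defines a complete right invariant vector field on $G$. Its flow is left translation by a one-parameter group $\exp(t\xi)$ of bisections, which acts on $M$ as the flow of $\varrho(\xi)$. The map $\exp\colon\Gamma(A)\to\Bis(\cG)_0$ is continuous. The adjoint action satisfies
\begin{equation}\label{eq:Ad}
\sigma\exp(\eta)\sigma^{-1}=\exp(\Ad(\sigma)\eta),\qquad \frac{\dd}{\dd t}\Ad(\exp t\xi)\eta=-\Ad(\exp t\xi)[\xi,\eta].
\end{equation}
The section $\Ad(\sigma)\eta$ has support $\sigma.\supp\eta$ and depends only on the restriction of $\sigma$ to a neighbourhood of $\supp\eta$. By \eqref{eq:Ad} we have $\Ad(\exp t\xi)=e^{-t\ad\xi}$ on every finite-dimensional $\ad\xi$-invariant subspace. If $[\xi,\eta]=0$, then $\exp(\xi+\eta)=\exp(\xi)\exp(\eta)$.
\end{setup}

\begin{lem}\label{lem:closed}
Let $S\subseteq\Bis(\cG)_0$ be a closed subgroup. Then $L(S):=\{\xi\mid\exp(\R\xi)\subseteq S\}$ is a closed linear subspace of $\Gamma(A)$. If $L(S)=\Gamma(A)$, then $S=\Bis(\cG)_0$.
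\end{lem}

\begin{proof}
The set $L(S)$ is closed because $\exp$ is continuous. Every $\sigma\in\Bis(\cG)_0$ is the endpoint of a smooth path starting at the unit, hence the time one map of the flow of a time dependent section $\xi_t$. So the remaining claims follow from the product formulae
$$\exp(\xi+\eta)=\lim_n\big(\exp(\tfrac1n\xi)\exp(\tfrac1n\eta)\big)^n,\qquad
\sigma=\lim_n\exp(\tfrac1n\xi_{(n-1)/n})\cdots\exp(\tfrac1n\xi_{0}).$$
For the corresponding flows on $G$ these are the usual approximations for ordinary differential equations, and they converge locally uniformly. The same holds for the prolongations of the flows to the iterated tangent bundles of $G$, so all derivatives converge. Restricting to the compact manifold $M\subseteq G$ gives convergence in $\Bis(\cG)$.
\end{proof}

\begin{defn}
A \emph{product chart of order $k$} is an open set $W\subseteq M$ together with a diffeomorphism $W\cong\R^k\times Y$ and an isomorphism of Lie algebroids $A|_W\cong T\R^k\times A_Y$ covering it. Here $A_Y$ is a Lie algebroid over a manifold $Y$, which need not be connected.
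\end{defn}

We use the splitting theorem of Dufour, Fernandes and Weinstein in the following form (see \cite[Section 4]{BLM19}): \emph{every point at which the anchor of a Lie algebroid has rank at least $k$ lies in a product chart of order $k$}. In such a chart, vector fields on $\R^k$ and sections of $A_Y$ are regarded as sections of $A|_W$. Sections of the first kind commute with those of the second kind.

\begin{setup}[The affine group on an interval]\label{setup:flat}
The following flattening is known as the Muller--Tsuboi trick, cf.\ \cite{Tsu84}. Fix an odd diffeomorphism $r\colon(-1,1)\to\R$ with $r(y)=y$ near $0$ and $r(y)=\exp(\exp(1/(1-y)))$ near $1$. Put
$$Z:=1/r',\qquad D:=r/r'\qquad\text{on }(-1,1).$$
Near $1$ we have $D(y)=(1-y)^2e^{-1/(1-y)}$ and $Z=D/r$. Hence $Z$ and $D$ extend by zero to smooth functions on $\R$. On $(-1,1)$ we have $Z\partial_y=\partial_r$ and $D\partial_y=r\partial_r$. Therefore
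\begin{equation}\label{eq:affine}
[D\partial_y,Z\partial_y]=-Z\partial_y\quad\text{on }\R.
\end{equation}
Note that $Z>0$ on $(-1,1)$ and $Z=1$ near $0$.
\end{setup}

\begin{setup}[Fixed vectors]\label{setup:fixed}
Let $(\pi,\cH)$ be a unitary representation of $\Bis(\cG)_0$. For $U\subseteq M$ open put
$$\cH^U:=\{v\in\cH\mid\pi(\exp\eta)v=v\text{ for all }\eta\in\Gamma_c(A|_U)\},$$
and let $P_U$ be the orthogonal projection onto $\cH^U$. These spaces have the following properties.
\begin{enumerate}[(i)]
\item $\pi(\sigma)\cH^U=\cH^{\sigma.U}$. This follows from \eqref{eq:Ad}.
\item $\cH^{\bigcup_iU_i}=\bigcap_i\cH^{U_i}$, and $\cH^M$ is the space of invariant vectors. To see this, apply Lemma \ref{lem:closed} to the stabiliser of a vector and use a partition of unity.
\item If $U\cap V=\emptyset$, then $P_U$ and $P_V$ commute. Indeed, by (i) the projection $P_U$ commutes with $\pi(\exp\eta)$ for all $\eta\in\Gamma_c(A|_V)$.
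\end{enumerate}
For a section $X\in\Gamma(A)$ we denote by $P_X$ the projection onto the vectors fixed by $\exp(\R X)$. By the mean ergodic theorem,
\begin{equation}\label{eq:ergodic}
P_X=\lim_{T\to\pm\infty}\frac1T\int_0^T\pi(\exp tX)\dd t\qquad\text{strongly}.
\end{equation}
\end{setup}

\section{A Mautner phenomenon for flows with two ends}\label{sect:mautner}

The classical Mautner lemma says that a vector fixed by a group element is also fixed by everything which this element contracts to the unit under conjugation. In the situation below the lemma does not apply directly, since conjugation by the flow squeezes supports and makes higher derivatives large. We first produce further symmetries of the matrix coefficients, and then contract with those.

\begin{prop}\label{prop:mautner}
Let $\R\times Y$ be a product chart of order one, with coordinate $y$ on $\R$, such that the anchor of $A_Y$ has positive rank everywhere. Put $B:=(-1,1)\times Y$, and let $X\in\Gamma(A)$ be any section with $X=Z(y)\partial_y$ on $B$. Then $P_X\leq P_B$ in every unitary representation of $\Bis(\cG)_0$.
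\end{prop}

\begin{proof}
Write $\tau_t:=\exp(tX)$, $P:=P_X$ and
$$\Theta(\sigma):=P\pi(\sigma)P,\qquad\sigma\in\Bis(\cG)_0.$$
Since $\pi(\sigma)$ is unitary, $\Theta(\sigma)=P$ holds if and only if $\sigma$ fixes $P\cH$ pointwise. By Lemma \ref{lem:closed}, the set
$$\fs:=\{\eta\in\Gamma_c(A|_B)\mid\Theta(\exp t\eta)=P\text{ for all }t\in\R\}$$
is a linear subspace of $\Gamma_c(A|_B)$, and it is relatively closed for the topology of $\Gamma(A)$. We have to show that $\fs=\Gamma_c(A|_B)$.

Fix $\theta,\theta_+\in C_c^\infty(\R)$ such that $\theta=1$ near $[-1,1]$, while $\theta_+=1$ near $1$ and $\theta_+=0$ near $-1$. Consider a section over $\R\times Y$ of the form
\begin{equation}\label{eq:xi}
\xi=\zeta+aZ(y)\partial_y,\qquad\zeta\in\Gamma_c(A_Y),\ a\in C_c^\infty(Y).
\end{equation}
It commutes with $Z\partial_y$. We put
$$\psi_s:=\exp(s\theta(y)\xi),\qquad u_s:=\exp(s\theta_+(y)\xi).$$
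The flow $\psi_s$ preserves $B$. Hence $\eta_s:=\Ad(\psi_s)\eta$ lies in $\Gamma_c(A|_B)$ whenever $\eta$ does.

\paragraph{Step 1:} \emph{For all $\eta\in\Gamma_c(A|_B)$ and $s\in\R$ we have}
\begin{equation}\label{eq:invariance}
\Theta(\exp\eta_s)=\Theta(\exp\eta).
\end{equation}
In the coordinate $r$ from \ref{setup:flat}, the flow $\tau_t$ acts on $B$ by $r\mapsto r+t$, and $\psi_s$ changes $r$ by at most $|s|\sup|a|$. Fix $s$ and $\eta$. For all large $t$, the trajectories of $\theta\xi$ which start near $\tau_t.\supp\eta$ stay in the region $\theta_+=1$ up to time $s$. So $u_s=\psi_s$ near $\tau_t.\supp\eta$. For all large negative $t$, the bisection $u_s$ is the unit near this set.

Since $[X,\theta\xi]=0$ on the $\tau$-invariant set $B$, formula \eqref{eq:Ad} gives $\Ad(\tau_t)(\theta\xi)=\theta\xi$ on $B$. Thus $\Ad(\psi_s)$ and $\Ad(\tau_t)$ commute on $\Gamma_c(A|_B)$. Together we obtain
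$$\Ad(u_s\tau_t)\eta=\begin{cases}\Ad(\tau_t)\eta_s&\text{for }t\gg0,\\ \Ad(\tau_t)\eta&\text{for }t\ll0.\end{cases}$$
For $t\gg0$ this gives $u_s\tau_t\exp(\eta)\tau_{-t}=\tau_t\exp(\eta_s)\tau_{-t}u_s$. Apply $\pi$ and multiply by $P$ on both sides:
$$P\pi(u_s)\pi(\tau_t)\pi(\exp\eta)P=P\pi(\exp\eta_s)\pi(\tau_{-t})\pi(u_s)P.$$
For $t\ll0$ the same equation holds with $\eta$ in place of $\eta_s$. We average these equations over $t\to+\infty$ and over $t\to-\infty$, respectively. By \eqref{eq:ergodic} the left-hand sides have the same limit, so
$$\Theta(\exp\eta_s)\Theta(u_s)=\Theta(u_s)\Theta(\exp\eta)=\Theta(\exp\eta)\Theta(u_s).$$
This holds for all $s$ and $\eta$. Use it for the pairs $(s/n,\eta_{js/n})$ with $j=0,\ldots,n-1$ and add up. The sum telescopes to
$$\big(\Theta(\exp\eta_s)-\Theta(\exp\eta)\big)\Theta(u_{s/n})=0.$$
Since $\Theta(u_{s/n})\to P$ strongly as $n\to\infty$, we obtain \eqref{eq:invariance}.

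In particular $\Ad(\psi_s)\fs\subseteq\fs$. Differentiating at $s=0$ yields
\begin{equation}\label{eq:normalise}
[\xi,\fs]\subseteq\fs\qquad\text{for all }\xi\text{ of the form \eqref{eq:xi}}.
\end{equation}

\paragraph{Step 2:} \emph{We have $h(y)\zeta\in\fs$ for all $h\in C_c^\infty((-1,1))$ and $\zeta\in\Gamma_c(A_Y)$.}
Fix $h$ and put $J:=\{\zeta\in\Gamma_c(A_Y)\mid h\zeta\in\fs\}$. By \eqref{eq:normalise}, this is an ideal of $\Gamma_c(A_Y)$.

Let $p\in Y$. By our hypothesis on the anchor, $A_Y$ has a product chart $\R\times N$ in which $p=(0,z_0)$. Denote the coordinate on $\R$ by $x$. Choose $\chi,\chi'\in C_c^\infty(N)$ with $\chi=1$ near $z_0$ and $\chi'=1$ on $\supp\chi$, and put
$$\zeta_0:=\chi Z(x)\partial_x,\qquad\xi:=\chi'D(x)\partial_x.$$
Then $[\xi,\zeta_0]=-\zeta_0$ by \eqref{eq:affine}. For this $\xi$ and $\eta=th\zeta_0$ we therefore have $\eta_s=e^s\eta$. Now \eqref{eq:invariance} gives
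$$\Theta(\exp\eta)=\lim_{s\to-\infty}\Theta(\exp(e^s\eta))=P.$$
Thus $\zeta_0\in J$, and $\zeta_0=\partial_x$ on an open neighbourhood $Y'$ of $p$.

We finish as in the work of Shanks and Pursell \cite{SP54} on ideals of vector fields. Let $\zeta$ be a section with compact support in $Y'$. Then $[\partial_x,x\zeta]\in J$. Choose $k\in C_c^\infty(Y')$ with $k=x^2/2$ near $\supp\zeta$. The section $[\partial_x,k\partial_x]\in J$ equals $x\partial_x$ near $\supp\zeta$, so $[x\partial_x,\zeta]\in J$ as well. Hence $J$ contains
$$[\partial_x,x\zeta]-[x\partial_x,\zeta]=\zeta+(\varrho(\zeta)x)\,\partial_x.$$
For $\zeta=f\partial_x$ with $f\in C_c^\infty(Y')$ the right-hand side is $2f\partial_x$. So all such sections lie in $J$, and then the same formula gives $\zeta\in J$ for arbitrary $\zeta$ supported in $Y'$. A partition of unity shows that $J=\Gamma_c(A_Y)$.

\paragraph{Step 3:} \emph{The direction of the flow.}
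For $h$, $\zeta$ and $a$ as above, Step 2 and \eqref{eq:normalise} show that $\fs$ contains
$$[h\zeta,aZ\partial_y]+Zh'\,a\zeta=hZ\,(\varrho(\zeta)a)\,\partial_y.$$
The function $hZ$ is an arbitrary element of $C_c^\infty((-1,1))$. The functions $\varrho(\zeta)a$ span $C_c^\infty(Y)$: in a chart as in Step 2, take $\zeta=f\partial_x$ and $a=x$ near $\supp f$. Thus $\fs$ contains all sections $h(y)\zeta$ and $h(y)f\partial_y$ with $f\in C_c^\infty(Y)$. These span a dense subspace of $\Gamma_c(A|_B)$, whence $\fs=\Gamma_c(A|_B)$.
\end{proof}

\begin{rem}
Compressing a representation to the fixed vectors of a subgroup, and deriving relations between the compressed operators from weak limits, is a method of Ismagilov and Olshanski, see \cite{Ism96,Ner96}. The additional ingredient in Step 1 is the comparison of the two ends. It requires a representation of the ambient group, because $u_s$ is not compactly supported in $B$.
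\end{rem}

\section{The support of a unitary representation}\label{sect:support}

In this section all orbits of $\cG$ have dimension at least two, and $(\pi,\cH)$ is a unitary representation of $\Bis(\cG)_0$. Then Proposition \ref{prop:mautner} applies in every product chart of order one. It expresses the projection of a box through ergodic averages of flows, and we use this to compare different open sets.

\begin{prop}\label{prop:commute}
For all open $U,V\subseteq M$ we have $P_UP_V=P_VP_U=P_{U\cup V}$.
\end{prop}

\begin{proof}
By \ref{setup:fixed}(ii) it suffices to show that the projections commute. We use repeatedly that an operator which commutes with a family of projections commutes with their infimum, and that $P_{\bigcup U_i}=\bigwedge_iP_{U_i}$.

Fix a product chart $W=\R\times Y$ of order one. By a \emph{box} we mean a set $I\times Y'$, where $I$ is a bounded open interval and $Y'\subseteq Y$ is open.

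\paragraph{Step 1:} \emph{Let $B=I\times Y'$ and $U=I'\times Y''$ be boxes such that $I\cap I'$ is an initial or a final segment of $I$ (possibly empty). Then $P_B$ and $P_U$ commute.}
After an affine change of $y$ we may assume that $I=(-1,1)$ and that the segment is initial. For $0\leq\chi\in C_c^\infty(Y')$ put $X_\chi:=\chi Z(y)\partial_y$. This section is the limit, as $\lambda\downarrow1$, of the sections $\chi Z(\lambda y)\partial_y\in\Gamma_c(A|_B)$. Hence $P_B\leq P_{X_\chi}$. By Proposition \ref{prop:mautner} we also have $P_{X_\chi}\leq P_{I\times Y_\chi}$, where $Y_\chi$ is the interior of $\{\chi=1\}$. The sets $Y_\chi$ cover $Y'$, so
\begin{equation}\label{eq:inf}
P_B=\bigwedge_\chi P_{X_\chi}.
\end{equation}
The flow of $X_\chi$ does not decrease $y$, preserves the $Y$-coordinate and fixes all points outside $B$. Therefore $\exp(tX_\chi).U\supseteq U$ for $t\geq0$. By \ref{setup:fixed}(i) we get $\pi(\exp tX_\chi)\cH^U\subseteq\cH^U$ for $t\geq0$, and \eqref{eq:ergodic} gives $P_{X_\chi}\cH^U\subseteq\cH^U$. Thus $P_U$ commutes with each $P_{X_\chi}$, and by \eqref{eq:inf} with $P_B$.

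\paragraph{Step 2:} \emph{The projections of any two boxes in $W$ commute.}
The only case left is $I=(a,b)$ and $I'=(c,d)$ with $a<c<d<b$. Then $B$ is the union of the boxes $(a,d)\times Y'$ and $(c,b)\times Y'$, and Step 1 applies to each of them.

\paragraph{Step 3:} \emph{Arbitrary open sets.}
Let $B$ be a box whose closure in $M$ lies in $W$. Every open $U\subseteq M$ is the union of $U\setminus\overline B$ and of boxes in $W$. By Step 2 and \ref{setup:fixed}(iii), $P_U$ commutes with $P_B$. Finally, by the splitting theorem every open $V$ is a union of such boxes $B$, taken from various charts.
\end{proof}

\begin{proof}[Proof of Theorem C]
It remains to construct $E$. The Borel $\sigma$-algebra of $\cF(M)$ is generated by the sets $\cF_U:=\{F\mid F\cap U=\emptyset\}$. Let $(U_j)_{j\in\N}$ be a base of the topology of $M$. The commuting projections $P_{U_j}$ have a joint spectral measure on $\{0,1\}^\N$. We define $E$ as its image under the map
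$$(e_j)_j\mapsto M\setminus\bigcup\{U_j\mid e_j=1\}.$$
Given an open set $U$, write $U=\bigcup_nV_n$ with $V_n$ open and $\overline{V_n}\subseteq U$. A sequence $(e_j)$ is mapped into $\cF_U$ if and only if each $\overline{V_n}$ is covered by finitely many $U_j$ with $e_j=1$. So the map is measurable, and
$$E(\cF_U)=\bigwedge_n\bigvee_OP_O,$$
where $O$ runs through the finite unions of basic sets which contain $\overline{V_n}$. Each of these satisfies $P_O\leq P_{V_n}$, and one of them is contained in $U$. Hence $P_U\leq E(\cF_U)\leq\bigwedge_nP_{V_n}=P_U$.

The family of sets $\cF_U$ is stable under finite intersections, so $E$ is unique. Uniqueness and \ref{setup:fixed}(i) give $\pi(\sigma)E(S)\pi(\sigma)^{-1}=E(\sigma.S)$ for all Borel sets $S\subseteq\cF(M)$.
\end{proof}

\section{Property (T) and the dimension of the orbits}\label{sect:T}

We first construct finite Kazhdan sets and bound their size for diffeomorphism groups. Then we show that a one-dimensional orbit is an obstruction.

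\subsection*{Orbits of dimension at least two}
\addcontentsline{toc}{subsection}{Orbits of dimension at least two}

\begin{setup}[Relative property (T)]\label{setup:relT}
Put $E_1=\left(\begin{smallmatrix}0&2\\0&0\end{smallmatrix}\right)$ and $E_2=\left(\begin{smallmatrix}0&0\\2&0\end{smallmatrix}\right)$. The matrices $e^{E_1},e^{E_2}$ freely generate a subgroup $F_2$ of finite index in $\SL_2(\Z)$. By the theorem of Kazhdan and Margulis, the pair $(F_2\ltimes\Z^2,\Z^2)$ has relative property (T), see \cite{Bur91} and \cite[Section 4.2]{BHV08}.

Let $Q_0$ be the generating set consisting of $e^{E_1},e^{E_2}$ and the standard basis of $\Z^2$. There is thus an absolute constant $C$ such that
\begin{equation}\label{eq:relT}
\|v-P_{\Z^2}v\|\leq C\max_{q\in Q_0}\|\pi(q)v-v\|
\end{equation}
for every unitary representation $\pi$ of $F_2\ltimes\Z^2$ and every vector $v$. Here $P_{\Z^2}$ is the projection onto the $\Z^2$-fixed vectors. The inequality is obtained by applying relative property (T) to the subrepresentation $\ker P_{\Z^2}$.
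\end{setup}

\begin{prop}\label{prop:local}
Let $K$ be a compact subset of a product chart of order two. There are an open set $B\supseteq K$ and a set $Q\subseteq\Bis(\cG)_0$ of at most four elements such that
$$\|v-P_Bv\|\leq C\max_{q\in Q}\|\pi(q)v-v\|$$
for every unitary representation $\pi$ of $\Bis(\cG)_0$ and every vector $v$.
\end{prop}

\begin{proof}
Denote the chart by $\R^2\times N$.

\paragraph{Step 1:} \emph{Vector fields on a cylinder.}
An oriented line $\{p\mid\langle p,\omega\rangle=r\}$ in the plane is given by a pair $(\omega,r)\in(\R^2\setminus0)\times\R$, up to a positive factor. The group $\SL_2(\R)\ltimes\R^2$ acts on these pairs by
$$\gamma.(\omega,r)=((\gamma^{-1})^{\mathsf T}\omega,r),\qquad w.(\omega,r)=(\omega,r+\langle w,\omega\rangle).$$
Choose a smooth closed curve $\Sigma\subseteq\R^2\setminus0$ which meets every ray from $0$ once and transversally, and which contains an open segment $\Sigma_0$ of the line $\omega_1=1$. Normalising $\omega\in\Sigma$ identifies the space of oriented lines with $\Sigma\times\R$. The translation by $tw$ is then the flow of $\langle w,\omega\rangle\partial_r$. The action of $e^{tE_i}$ is linear in $r$, so it is the flow of a field $v_i+b_i\,r\partial_r$, where $v_i$ is a vector field and $b_i$ a function on $\Sigma$.

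Substituting $r=r(y)$ as in \ref{setup:flat}, we obtain the fields
$$X_w:=\langle w,\omega\rangle Z(y)\partial_y,\qquad V_i:=v_i+b_iD(y)\partial_y,\qquad V_0:=D(y)\partial_y.$$
They are smooth for all $(\omega,y)\in\Sigma\times\R$, and they satisfy
\begin{equation}\label{eq:relations}
[X_w,X_{w'}]=0,\qquad[V_i,X_w]=-X_{E_iw}\quad(i=1,2),\qquad[V_0,X_w]=-X_w.
\end{equation}
For $|y|<1$ these relations come from the group action and from \eqref{eq:affine}. For $|y|\geq1$ both sides vanish.

\paragraph{Step 2:} \emph{A homomorphism $F_2\ltimes\Z^2\to\Bis(\cG)_0$.}
Embed the cylinder $\Sigma\times\R$ as an open subset of $\R^2$. After a translation and a dilation of $\R^2$, the set $\Sigma_0\times(-1,1)$ contains the projection of $K$ to $\R^2$. Choose $\chi\in C_c^\infty(N)$ with $\chi=1$ on an open neighbourhood $N_0$ of the projection of $K$ to $N$. Choose also $\kappa\in C_c^\infty(\Sigma\times\R\times N)$ with $\kappa=1$ near $\Sigma\times[-1,1]\times\supp\chi$.

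Then $\chi X_w$ and $\kappa V_i$ are global sections of $A$, and they again satisfy \eqref{eq:relations}. By \ref{setup:flows}, the map $w\mapsto\exp(\chi X_w)$ is a homomorphism on $\R^2$, and conjugation by $\exp(\kappa V_i)$ replaces $w$ by $e^{E_i}w$ for $i=1,2$. Since $F_2$ is free, the assignments
$$e^{E_i}\mapsto\exp(\kappa V_i),\qquad w\mapsto\exp(\chi X_w)$$
define a homomorphism $F_2\ltimes\Z^2\to\Bis(\cG)_0$. Let $Q$ be the image of $Q_0$, and put
$$B:=\Sigma_0\times(-1,1)\times N_0.$$

\paragraph{Step 3:} \emph{Every $\Z^2$-fixed vector $v$ lies in $\cH^B$.}
Put $X:=\chi X_{(1,0)}$, $\tau_t:=\exp(tX)$ and $\delta_s:=\exp(s\kappa V_0)$. Then $\delta_s\tau_t\delta_{-s}=\tau_{e^st}$. Fix $t\in\R$ and put $s_n:=\log(1+t/n)$ for large $n\in\N$. We have $\tau_t=\delta_{s_n}\tau_n\delta_{-s_n}\tau_{-n}$. Since $\tau_n$ fixes $v$,
$$\|\pi(\tau_t)v-v\|\leq2\|\pi(\delta_{-s_n})v-v\|\longrightarrow0.$$
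So $v$ is fixed by the whole flow $\tau$. On $B$ we have $X=Z(y)\partial_y$. Proposition \ref{prop:mautner} applies with $Y=\Sigma_0\times N_0$ and $A_Y=T\Sigma_0\times A_N|_{N_0}$, and it gives $v\in\cH^B$.

We have shown $P_{\Z^2}\leq P_B$, so the claim follows from \eqref{eq:relT}.
\end{proof}

\begin{prop}\label{prop:global}
Assume that $M$ is covered by $m$ product charts of order two. Then there is a set $Q\subseteq\Bis(\cG)_0$ of at most $4m$ elements such that
\begin{equation}\label{eq:gap}
\|v-P_Mv\|\leq C\sqrt m\,\max_{q\in Q}\|\pi(q)v-v\|
\end{equation}
for every unitary representation $\pi$ and every vector $v$. In particular, $Q$ is a Kazhdan set with Kazhdan constant $1/(C\sqrt m)$.
\end{prop}

\begin{proof}
Shrink the cover to a cover by compact sets $K_1,\ldots,K_m$. Proposition \ref{prop:local} yields open sets $B_i\supseteq K_i$ and finite sets $Q_i$, and we put $Q:=\bigcup_iQ_i$. All orbits have dimension at least two. So by Proposition \ref{prop:commute} the projections $P_{B_i}$ commute and have product $P_M$. Hence $1-P_M\leq\sum_i(1-P_{B_i})$, and
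$$\|v-P_Mv\|^2\leq\sum_{i=1}^m\|v-P_{B_i}v\|^2\leq mC^2\max_{q\in Q}\|\pi(q)v-v\|^2.$$
Finally, the vector $P_Mv$ is invariant by \ref{setup:fixed}(ii).
\end{proof}

\subsection*{Uniform constants for diffeomorphism groups}
\addcontentsline{toc}{subsection}{Uniform constants for diffeomorphism groups}

The pair groupoid of $M$ has bisection group $\Diff(M)$ and Lie algebroid $TM$. A product chart of order two is here just an open set diffeomorphic to some $\R^2\times N$. In particular, a finite disjoint union of such charts is again one. Theorem B, with $\varepsilon_0=1/(3C)$, follows from Proposition \ref{prop:global} and the next lemma.

\begin{lem}
A closed manifold $M$ of dimension $n\geq2$ is covered by nine open sets of the form $\R^2\times N$.
\end{lem}

\begin{proof}
The linear maps $\R^n\to\R^2$ of rank one have codimension $n-1$, and the zero map has codimension $2n>n$. By Thom's transversality theorem there is thus a smooth map $M\to\R^2$ whose critical set is a compact one-dimensional submanifold. As $n\geq2$, three copies of this submanifold in general position have empty intersection. Composing with diffeomorphisms of $M$, we obtain three maps without a common critical point. So $M$ is a union of three compact sets $K$, each with a map $f\colon M\to\R^2$ which is a submersion near $K$. It suffices to cover such a set $K$ by three charts.

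Choose vector fields $Y_1,Y_2$ on $M$ which lift the coordinate fields of $\R^2$ on an open neighbourhood $O$ of $K$. For $x\in\R^2$ let $\phi_x$ be the time one map of $x_1Y_1+x_2Y_2$. Choose an open neighbourhood $O'$ of $K$ and $\delta>0$ such that $\phi_x(K)\subseteq O'$ and $\phi_x(O')\subseteq O$ whenever $|x|<\delta$. Then $f(\phi_x(z))=f(z)+x$ for all $z\in O'$ and $|x|<\delta$.

Let $R\subseteq\R^2$ be an open rectangle of diameter less than $\delta$, and let $p\in R$. The map
$$R\times(f^{-1}(p)\cap O')\to f^{-1}(R),\qquad(x,z)\mapsto\phi_{x-p}(z)$$
is an open embedding, with inverse $q\mapsto(f(q),\phi_{p-f(q)}(q))$ on its image. The image contains $K\cap f^{-1}(R)$.

By slightly enlarging the bricks of a fine brick wall, we cover $f(K)$ by three finite families of such rectangles, each family consisting of pairwise disjoint rectangles. Each family gives one chart.
\end{proof}

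\subsection*{One-dimensional orbits}
\addcontentsline{toc}{subsection}{One-dimensional orbits}

Diffeomorphisms of the circle almost preserve the Liouville measure on pairs of points, which gives the cocycle used in \cite{Nav02}. We average this construction over the one-dimensional orbits of a groupoid.

\begin{prop}\label{prop:one}
Assume that all orbits of $\cG$ have positive dimension and that some orbit is one-dimensional. Then $\Bis(\cG)_0$ does not have property (FH).
\end{prop}

\begin{proof}
The rank of the anchor is lower semicontinuous. Hence the union $M_1$ of the one-dimensional orbits is compact.

\paragraph{Step 1:} \emph{The space of arcs.}
Fix a Riemannian metric on $M$, and let $S$ be the set of unit vectors in the lines $\varrho(A_x)$, $x\in M_1$. Locally $S$ consists of the values of $\pm\varrho(e)$ on $M_1$, where $e$ is a smooth local section with $|\varrho(e)|=1$. Thus $S$ is compact, and each $u\in S$ is the initial velocity of a unique unit speed curve $c_u\colon\R\to M$ in an orbit. These curves have uniformly bounded acceleration, and $\varphi_t(u):=\dot c_u(t)$ is a continuous flow on $S$ without fixed points. Choose a $\varphi$-invariant probability measure $\nu$ on $S$.

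The group $\Bis(\cG)_0$ acts on $S$ by normalised derivatives. We have
$$\sigma.c_u(t)=c_{\sigma.u}(f_{\sigma,u}(t)),\qquad\text{where}\quad f_{\sigma,u}(t):=\int_0^t\Big|\frac{\dd}{\dd s}\sigma.c_u(s)\Big|\dd s.$$
For $f=f_{\sigma,u}$, the functions $f'$, $1/f'$ and $f''$ are bounded on $\R$, uniformly in $u$ and locally uniformly in $\sigma$. We obtain a continuous action on
$$\Omega:=S\times(0,\infty),\qquad\sigma.(u,t):=(\sigma.u,f_{\sigma,u}(t)).$$
We think of $(u,t)$ as the arc $c_u|_{[0,t]}$, and we give $\Omega$ the measure $\mu:=\nu\otimes t^{-2}\dd t$.

\paragraph{Step 2:} \emph{An affine isometric action.}
Join $\sigma$ to the unit by a smooth path, and let $a(u)$ be the signed length which the base point of $u$ travels along its orbit. Then $a$ is continuous on $S$, and
$$\sigma.u=\varphi_{a(u)}(u),\qquad f_{\sigma,u}(t)=t+a(\varphi_tu)-a(u).$$
For $k\in C(S)$, a substitution gives
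$$\int_0^Tk(\sigma.\varphi_tu)f'_{\sigma,\varphi_tu}(0)\dd t=\int_{a(u)}^{T+a(\varphi_Tu)}k(\varphi_su)\dd s.$$
Integrate against $\nu$, divide by $T$ and let $T\to\infty$. Since $a$ is bounded, we get
$$\int k(\sigma.u)f'_{\sigma,u}(0)\dd\nu(u)=\int k\dd\nu.$$
So the Jacobian of $\sigma$ on $(\Omega,\mu)$ is
$$J_\sigma(u,t)=\frac{f'(0)f'(t)\,t^2}{f(t)^2},\qquad f=f_{\sigma,u}.$$
The bounds from Step 1 give $|J_\sigma^{1/2}-1|\leq c\min(t,1)$, where $c$ is locally uniform in $\sigma$. The right-hand side lies in $L^2(\mu)$. Hence
$$\sigma^{-1}.\Phi:=J_\sigma^{1/2}\cdot(\Phi\circ\sigma)$$
defines an isometric action on the affine Hilbert space $1+L^2(\mu;\R)$. By dominated convergence, the orbit map of $\Phi$ is continuous if $\Phi-1\in C_c(\Omega)$. Such $\Phi$ are dense, so the action is continuous.

\paragraph{Step 3:} \emph{There is no fixed point.}
Pick $u_0\in\supp\nu$ and a product chart $\R\times Y$ in which $u_0$ is a positive multiple of $\partial_y$ at a point $(0,p_0)$. The set $M_1$ meets the chart in $\R\times Y_1$, where $Y_1\subseteq Y$ is closed. Let $Y_0$ be a compact neighbourhood of $p_0$ in $Y_1$. Consider the vectors in $S$ over $[-1,1]\times Y_0$ which point in the direction of $\partial_y$. By invariance, $\nu$ is on this set the product of arc length and a finite measure on $Y_0$. The latter is non-zero, since $u_0\in\supp\nu$.

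For $0<\delta<1$ let $\Omega_\delta$ be the set of arcs which run inside a line $\R\times\{p\}$, $p\in Y_0$, from a point with $y\in(-1,-\delta)$ to a point with $y\in(\delta,1)$. Then $\mu(\Omega_\delta)<\infty$. Moreover $\mu(\Omega_\delta)\to\infty$ as $\delta\to0$, because $(s+s')^{-2}$ is not integrable near the corner of the quadrant $s,s'>0$.

Take $\chi\in C_c^\infty(Y)$ with $\chi=1$ on $Y_0$. The flow of $\chi D(y)\partial_y$ moves each $\Omega_\delta$ onto every other one. If $\Phi$ were a fixed point, the finite number $\|\Phi\|_{L^2(\Omega_\delta)}$ would therefore not depend on $\delta$. This contradicts
\[\|\Phi\|_{L^2(\Omega_\delta)}\geq\mu(\Omega_\delta)^{1/2}-\|\Phi-1\|_{L^2(\mu)}.\qedhere\]
\end{proof}

\subsection*{Proof of the main theorem and consequences}
\addcontentsline{toc}{subsection}{Proof of the main theorem and consequences}

\begin{proof}[Proof of Theorem A]
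If (a) holds, then finitely many product charts of order two cover $M$, by the splitting theorem and compactness. So (b) follows from Proposition \ref{prop:global}. Clearly (b) implies (c). By Delorme's theorem, property (T) implies property (FH) for every topological group \cite[Theorem 2.12.4]{BHV08}. Finally, (d) implies (a) by Proposition \ref{prop:one}.
\end{proof}

\begin{proof}[Proof of Corollary D]
(a) A continuous cocycle $b$ defines the affine action $\sigma.v=\pi(\sigma)v+b(\sigma)$. By Theorem A it has a fixed point, so $b$ is a coboundary.

(b) Conjugation by $\pi$ is a continuous isometric action on the affine Hilbert space of all operators $p+k$ with $k$ self-adjoint and Hilbert--Schmidt. Let $T$ be a fixed point. Its spectral projection $p':=1_{(1/2,\infty)}(T)$ commutes with $\pi$. The operator $T^2-T$ is Hilbert--Schmidt, and $|1_{(1/2,\infty)}(x)-x|\leq2|x^2-x|$ for all $x\in\R$. Hence $p'-T$ is Hilbert--Schmidt, and so is $p'-p$.

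(c) Property (T) passes to quotients. Conversely, assume that $\pi_0(\Bis(\cG))$ has a finite Kazhdan set. Lift it to a finite set $Q'\subseteq\Bis(\cG)$, and let $Q$ be as in Proposition \ref{prop:global}. In a unitary representation of $\Bis(\cG)$, the space $\cH^M$ is a subrepresentation which factors through $\pi_0(\Bis(\cG))$. If a unit vector $v$ is moved sufficiently little by $Q\cup Q'$, then $\|P_Mv\|\geq1/2$ by \eqref{eq:gap}, and $P_Mv$ is moved by $Q'$ no more than $v$ is. Thus $\cH^M$ contains a non-zero vector which is invariant under $\Bis(\cG)$.
\end{proof}

\begin{rem}
We close with two comments on the scope of the results.
\begin{enumerate}
\item If zero-dimensional orbits are allowed, the dimensions of the orbits no longer decide the question. Over a point, $\Bis(\cG)$ is an arbitrary Lie group. For $K$ compact semisimple and $\dim M\geq1$, the gauge group $C^\infty(M,K)_0$ does not have property (T), because the cocycle $g\mapsto\dd g\,g^{-1}$ of the energy representation \cite{GGV77} is unbounded. For $\dim M\geq2$, Corollary D shows that no unbounded cocycle of the gauge group is the restriction of a continuous cocycle for a unitary representation of $C^\infty(M,K)_0\rtimes\Diff(M)_0$.
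\item The proof of Proposition \ref{prop:mautner} needs a flow with wandering points. It does not apply to groups of volume preserving or symplectic diffeomorphisms, and we make no claim about these groups.
\end{enumerate}
\end{rem}

\end{document}
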